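\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Finite-rank complex deformations of random band matrices: universality up to the sharp threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H$ be a one-dimensional Gaussian block band matrix of size $N$ and band width $W$, complex Hermitian or real symmetric, and let $\Gamma\ge0$ have fixed rank. We prove that if $W^2/N\to\infty$, however slowly, then near any bulk energy the rescaled eigenvalues of $H+i\Gamma$ converge, with all their correlation functions, to the same point process as for the GUE (GOE). No sigma-model approximation is made. We also prove that the condition on $W$ cannot be relaxed.
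\end{abstract}

\section{Introduction}\label{s:1}

When a chaotic quantum system is coupled to $M$ open channels, its levels become resonances. In the random matrix description (see the review \cite{FSav}) these are, up to conjugation, the eigenvalues $z_1,\dots,z_N$ of
\begin{equation}\label{calH}
\mathcal H=H+i\Gamma,\qquad \Gamma=\mathrm{diag}\{\gamma_1,\dots,\gamma_M,0,\dots,0\},
\end{equation}
where $H$ is a Hermitian random matrix, and $M$ and $\gamma_a>0$ are fixed. A typical $\Im z_j$ is of order $1/N$. For the Gaussian Unitary Ensemble (GUE), the density of the $z_j$ on this scale was found by Fyodorov and Sommers \cite{FS}, and the higher correlation functions by Fyodorov and Khoruzhenko \cite{FK}. The same answers are expected whenever the eigenvectors of $H$ are delocalized.

Here $H$ is a block band matrix. It is block tridiagonal, with $n$ diagonal blocks $A_j$ and upper blocks $B_j=H_{j,j+1}$, all independent and of size $W\times W$, so $N=nW$. The entries of the block $(j,k)$ have variance $S_{jk}/W$, where
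\begin{equation}\label{S}
S=I+\beta\Delta,\qquad 0<\beta\le1/3,
\end{equation}
and $\Delta$ is the Neumann Laplacian on $\{1,\dots,n\}$. More precisely, $A_j/\sqrt{S_{jj}}$ is a GUE matrix and $B_j$ has i.i.d.\ centred complex Gaussian entries of variance $\beta/W$. In the real case $A_j/\sqrt{S_{jj}}$ is a GOE matrix and the entries of $B_j$ are real. The limiting density of states is $\rho(E)=(2\pi)^{-1}\sqrt{4-E^2}$.

For fixed $\beta$, the local statistics of $H$ were predicted to change from Wigner--Dyson to Poisson at $W\sim\sqrt N$ \cite{FM}. M.~and T.~Shcherbina \cite{SS:un} obtained the GUE two-point function for $W\ge Cn\log^5n$. Yau and Yin \cite{YY}, and for general entries and profiles Erd\H os and Riabov \cite{ER}, proved delocalization and bulk universality for $W\ge N^{1/2+\epsilon}$. Localization and Poisson statistics were proved, with logarithmic margins, by Drogin \cite{Dr} and by Fan and Zou \cite{FZ}. For the complex model on a ring, Ghosal and Remy \cite{GR} proved quantum unique ergodicity as soon as $W^2/N\to\infty$. They also constructed the limit at $W^2\asymp N$, and recovered the sine and Poisson processes at the ends of this critical family.

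All these works concern $\Gamma=0$. The deformed band matrix was studied by M.~and T.~Shcherbina \cite{SS} in the sigma-model approximation. They take $\beta=b/W$, let $W\to\infty$ with $b,n$ fixed, and then let $b,n\to\infty$ with $b>n\log^3n$. For complex $H$ and $|E|\le\sqrt2$, they show that a generating function for the density of the $z_j$ tends to its GUE value. Physical predictions for longer samples can be found in \cite{FST}.

Our aim is to treat the band matrix itself and to find the exact range of universality. Fix $E\in(-2,2)$ and consider the point process
\[
\Pi_N=\{N(z_j-E)\}_{j=1}^N\subset\C .
\]
Let $\{y_k\}$ be the sine process of the relevant symmetry class, with intensity $\rho(E)$. Let $\xi_k$ be independent standard Gaussian vectors in $\C^M$ (in $\mathbb R^M$ in the real case). Define
\begin{equation}\label{F}
F(\zeta)=-\frac E2+\lim_{r\to\infty}\sum_{|y_k|\le r}\frac{\xi_k\xi_k^*}{y_k-\zeta}.
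\end{equation}
We identify $\Gamma$ with its $M\times M$ corner and denote by $\Pi_\Gamma$ the zeros of $\det(I+i\Gamma F(\zeta))$, counted with multiplicity. They lie in the open upper half-plane $\C_+$.

\begin{theorem}\label{t:1}
Let $H$ be complex or real, let $\beta\in(0,1/3]$ possibly depend on $N$, and assume that $\beta W/n\to\infty$. Then for every $E\in(-2,2)$ and every $\Gamma$ of (\ref{calH}), $\Pi_N$ converges in law to $\Pi_\Gamma$ in the vague topology on $\C$, and all its correlation measures converge vaguely to those of $\Pi_\Gamma$. The rescaled eigenvalues of $H$ converge in the same sense to the sine process.
\end{theorem}

For fixed $\beta$ the hypothesis is $W^2/N\to\infty$. For $\beta=b/W$ it is $b/n\to\infty$, which contains the regime of \cite{SS}. The case $n=1$ is the GUE (GOE), so in the complex case $\Pi_\Gamma$ is the process studied in \cite{FS,FK}. To our knowledge, even the last assertion of the theorem was not known in this range.

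The second theorem shows that the range is optimal.

\begin{theorem}\label{t:2}
Let $\beta$ be fixed, $E\in(-2,2)$ and $W\to\infty$.
\begin{itemize}
\item[(i)] If $W^2/N\to0$, then $\E\,\Pi_N(\mathcal K)\to0$ for every $\Gamma$ and every compact $\mathcal K\subset\C_+$.
\item[(ii)] Suppose that $W^2/N$ does not tend to infinity. Then for every $\Gamma$ and all sufficiently small $t>0$, the density $\E\,\Pi_N$ for the deformation $t\Gamma$ does not converge to $\E\,\Pi_{t\Gamma}$. If $M=1$, then $\Pi_N$ does not converge in law to $\Pi_\Gamma$ for any $\gamma_1>0$, except possibly when $(E,\gamma_1)=(0,1)$.
\end{itemize}
\end{theorem}

We do not identify the limit for $W^2\asymp N$. In that window and for $M\ge2$, we prove the failure of universality only at weak coupling.

The proof of Theorem \ref{t:1} does not use supersymmetry. We switch on the blocks one after another and move the spectral parameter along the characteristics, as in \cite{vSW,YY,ER}. Growing the sample slice by slice is the idea behind the Dorokhov--Mello--Pereyra--Kumar equation, which is also used in \cite{GR}. The main point is that the error in the local law is contracted at each step, so each block costs only $O(1/(\beta W))$. The gain for traceless observables goes back to \cite{CES}, and random Herglotz functions like (\ref{F}) were studied in \cite{AW}. Theorem \ref{t:2} adapts the conditioning argument of Drogin \cite{Dr}, which builds on \cite{CS,CPSS}.

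Section \ref{s:2} introduces the flow and Section \ref{s:3} contains the estimates along it. Theorems \ref{t:1} and \ref{t:2} are proved in Sections \ref{s:4} and \ref{s:5}. The quoted results are stated in the Appendix.

\subsection{Notation}
Constants $C,c>0$ are uniform for $E$ in compact subsets of $(-2,2)$. They do not depend on $n,W,\beta$ or on the parameter $K$ below, and $o(1)$ refers to $N\to\infty$ with $K$ fixed. Further:
\begin{itemize}
\item $\varkappa=0$ in the complex case and $\varkappa=1$ in the real case;
\item $m=-E/2+i\pi\rho(E)$, so that $m=-(E+m)^{-1}$;
\item $P_j$ is the projection on the $j$th block, $Y_{jk}$ are the blocks of $Y$, $\langle Y\rangle=W^{-1}\Tr Y$, $\Im Y=(Y-Y^*)/2i$, and $\|\cdot\|_p$ are the Schatten norms;
\item $E+x_k/N$ and $\psi_k$ are the eigenvalues and unit eigenvectors of $H$, and $w_k=n|P_1\psi_k|^2$;
\item $G(\zeta)=(H-E-\zeta/N)^{-1}$, and $F_N(\zeta)$ is its upper left $M\times M$ corner;
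\item $X_j=A_j+D_j$, where $D_n=-E$ and $D_j=-E-B_jX_{j+1}^{-1}B_j^*$; these Schur complements are a.s.\ invertible;
\item $\Phi:\C^W\to\C^N$ is given by $(\Phi v)_1=v$ and $(\Phi v)_{j+1}=-X_{j+1}^{-1}B_j^*(\Phi v)_j$;
\item $R(\zeta)=(X_1-\zeta/W)^{-1}$, $Q=\Phi^*\Phi/N$, and $V=Q-W^{-1}$.
\end{itemize}
The law of $H$ is unchanged by unitary (orthogonal) conjugations of the first block. We call this property \emph{invariance}.

\section{Stochastic representation of the resolvent}\label{s:2}

Fix $K\ge1$. We generate the blocks in the order $A_n,B_{n-1},A_{n-1},\dots,B_1,A_1$. Each is the end point of a matrix Brownian motion, started at zero, whose entries gain variance at the rate $1/W$. The $k$th \emph{site stage} produces $A_k$ and has length $S_{kk}$. For $k>1$ it is followed by a \emph{bond stage} of length $\beta$, which produces $B_{k-1}$. Let $H(t)$, $0\le t\le T$, be the resulting process, and let $S(t)/W$ be its variance profile. Put
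\[
\cG=\cG_t=\Big(H(t)-\sum_jZ_jP_j\Big)^{-1},\qquad
Z_j=E+m\sum_k\big(S_{jk}-S_{jk}(t)\big)+\frac{iK}W\one_{j=1},
\]
and $\eta_j=\Im Z_j$, $\delta_j=\langle\cG_{jj}\rangle-m$. The inverse exists because the $X_j$ are invertible. A block not yet reached has $\cG_{jj}=m$, up to $O(K/W)$ if $j=1$. At the end $\cG_T=(H-E-iKP_1/W)^{-1}$. We have the Ward identities
\begin{equation}\label{Ward}
\Im\cG=\sum_j\eta_j\,\cG P_j\cG^*=\sum_j\eta_j\,\cG^*P_j\cG,
\end{equation}
and It\^o's formula gives
\begin{equation}\label{Ito}
d\cG=-\cG\,dH\,\cG+\cG\Theta\cG\,dt,\qquad
\Theta=\sum_{j,k}\dot S_{jk}\Big(\delta_kP_j+\frac\varkappa WP_j\cG P_k\Big).
\end{equation}

In the $k$th site stage the only \emph{active} block is $k$, and we give it the weight $\Lambda_k=\eta_k(t)$. In the following bond stage the active blocks are $k$ and $k-1$, with $\Lambda_k=\beta$ and $\Lambda_{k-1}=1$. With all indices running over active blocks, set
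\[
\Lambda=\sum_j\Lambda_jP_j,\quad u=(W\Lambda_j\delta_j)_j,\quad
\nu=\frac1W\sum_{j,k}\frac{\dot S_{jk}}{\Lambda_j\Lambda_k},\quad \theta=\nu(1+|u|).
\]
Thus $\nu=(W\eta_k^2)^{-1}$ in a site stage and $\nu=2/(\beta W)$ in a bond stage. For any adapted matrix $Y$, the martingale $d\cM=\Tr(Y\,dH)$ has bracket
\begin{equation}\label{QV}
d[\cM]\le C\nu\,\|\Lambda^{1/2}Y\Lambda^{1/2}\|_2^2\,dt .
\end{equation}

Let $\tau$ be the first time at which $|\delta_j|\ge\delta_*$ for an active $j$, or at which, in a bond stage, one of the bounds
\begin{equation}\label{bond}
\|\Lambda^{1/2}\cG\Lambda^{1/2}\|<C_*,\qquad \|B_{k-1}(t)\|<C_*\sqrt\beta
\end{equation}
fails. We put $\tau=\infty$ if this never happens. The constant $\delta_*\le\Im m/2$ will be chosen in Section \ref{s:3}.

\begin{lemma}\label{l:bond}
There is $C_*$ such that (\ref{bond}) holds throughout any given bond stage with probability at least $1-Ce^{-cW}$. Moreover, for $t<\tau$,
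\begin{equation}\label{basic}
\|\Lambda^{-1/2}\Theta\Lambda^{-1/2}\|\le C\theta,\qquad
\cG\Lambda\cG^*\le C\,\Im\cG_{t'},\qquad \cG^*\Lambda\cG\le C\,\Im\cG_{t'},
\end{equation}
where $t'=t$ in a site stage, and $t'$ is the beginning of the stage in a bond stage.
\end{lemma}

\begin{proof}
Let $s\in[0,\beta]$ be the time elapsed in the bond stage, and let $B$ be the current value of $B_{k-1}$. Then
\[
\cG_{kk}^{-1}=X_k-(\beta-s)m+B^*B/Z_{k-1},\qquad c\le\Im Z_{k-1}\le|Z_{k-1}|\le C .
\]
Let $\mathcal U$ be the spectral subspace of $X_k$ for a small fixed interval around $0$. By (\ref{tail}), $\dim\mathcal U\le W/4$ outside an event of probability $e^{-cW}$. The process $B$ is independent of $\mathcal U$. We apply the usual bounds on the extreme singular values of Gaussian matrices at a fixed finite set of values of $s/\beta$, and L\'evy's maximal inequality in between. Outside an event of probability $Ce^{-cW}$ this gives $\|B\|\le C\sqrt\beta$ for all $s$, and $|Bv|\ge c\sqrt\beta|v|$ for $v\in\mathcal U$ and $s\ge\beta/2$.

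Suppose that $|v|=1$ and $|\cG_{kk}^{-1}v|\le h\beta$ with $h$ small. The imaginary part of the quadratic form gives $\beta-s+|Bv|^2\le Ch\beta$, and then $|X_kv|\le C\sqrt h$. Hence $s\ge\beta/2$, and $v$ is within $C\sqrt h$ of $\mathcal U$. So $|Bv|\ge(c-C\sqrt h)\sqrt\beta$, a contradiction. Therefore $\|\cG_{kk}\|\le C/\beta$. The Schur formula now bounds $\cG_{k,k-1}$ and $\cG_{k-1,k}$ by $C\beta^{-1/2}$, and $\cG_{k-1,k-1}$ by $C$. This is (\ref{bond}).

The first bound in (\ref{basic}) follows from the definitions. In a site stage the other two follow from (\ref{Ward}). In a bond stage, $Y=\cG_t^{-1}-\cG_{t'}^{-1}$ is supported on the active blocks and $\|\Lambda^{-1/2}Y\Lambda^{-1/2}\|\le C$. By the resolvent identity and (\ref{bond}), $\cG_t\Lambda^{1/2}$ equals $\cG_{t'}\Lambda^{1/2}$ times a bounded matrix. The same holds for the adjoints. It remains to use (\ref{Ward}) at the time $t'$.
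\end{proof}

\section{Estimates along the flow}\label{s:3}

Let $t_0$ and $t_1$ be the beginnings of the last bond stage and of the last site stage ($t_0=t_1=0$ if $n=1$).

\subsection{The local law on the active blocks}

\begin{proposition}\label{p:law}
Assume that $\beta W\to\infty$ and $n=O(\beta W)$. There are constants $\delta_*>0$ and $c_2\in(0,1/2]$ such that
\begin{equation}\label{ubound}
\E|u_t|^2\one_{t<\tau}\le C+CK^2\eta_1(t)^{c_2}\one_{t\ge t_0},
\end{equation}
$\PP(\tau\le t_1)=o(1)$, and $\PP(\tau\le T)\le CK^{-2}+o(1)$.
\end{proposition}

\begin{proof}
\emph{Site stage.} We omit the index $k$ and write $R=\cG_{kk}=(A(t)+D-\omega)^{-1}$, where $\omega=Z-E$. Then $RR^*=\Im R/\eta$, $\dot\eta=-\Im m$, and
\begin{equation}\label{dR}
dR=-R\,dA\,R+(\delta R^2+\varkappa W^{-1}R^3)\,dt .
\end{equation}
Hence $\phi=u$ satisfies
\begin{equation}\label{lin}
d\phi=\alpha\phi\,dt+f\,dt+d\cM,\qquad \alpha=\langle R^2\rangle-\Im m/\eta,
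\end{equation}
with $|f|\le C/\eta$ and $d[\cM]\le C\,dt/\eta$ before $\tau$. Note that
\begin{equation}\label{Rea}
\Re\alpha=\Im\delta/\eta-2\langle(\Im R)^2\rangle .
\end{equation}

We claim that for a small $c_1>0$, independent of $\delta_*$, the event
\[
\Omega_t=\{t<\tau,\ \langle(\Im R)^2\rangle<c_1/\eta\}
\]
has probability at most $Ce^{-W\eta}$. During the first $1/6$ of a unit of time we have $\eta\ge c$, and $\langle(\Im R)^2\rangle\ge\langle\Im R\rangle^2\ge c$, so $\Omega_t$ is empty. Afterwards (\ref{tail}) applies to $A(t)+D$. Outside an event of probability $Ce^{-W\eta}$, for every $j\ge0$ this matrix has at most $C2^jW\eta$ eigenvalues within $2^j\eta$ of $\Re\omega$. For a large fixed $j$, the eigenvalues further away contribute at most $\Im m/4$ to $\langle\Im R\rangle\ge\Im m/2$. The Cauchy--Schwarz inequality for the remaining ones proves the claim.

Take $\delta_*\le c_1$ and $c_2=c_1/\Im m$, decreasing $c_1$ so that $c_2\le1/2$. By (\ref{Rea}), $\Re\alpha\le(-1+2\cdot\one_{\Omega_t})c_1/\eta$ before $\tau$. Apply It\^o's formula to $\eta^{-c_2}|\phi|^2$, using $2|\phi f|\le c_1|\phi|^2/\eta+\eta|f|^2/c_1$. For any solution of (\ref{lin}) and any stopping time $\sigma\le\tau$, with $t_*$ the beginning of the stage, we get
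\begin{multline}\label{damp}
\E|\phi_t|^2\one_{t<\sigma}\le\Big(\frac{\eta(t)}{\eta(t_*)}\Big)^{c_2}\E|\phi_{t_*}|^2\one_{t_*<\sigma}\\
+C\,\E\int_{t_*}^t\one_{s<\sigma}\Big(\frac{\eta(t)}{\eta(s)}\Big)^{c_2}\Big(\eta|f|^2ds+\frac{|\phi|^2}\eta\one_{\Omega_s}ds+d[\cM]\Big).
\end{multline}
For $\phi=u$ we have $|u|\le W\eta$, so the last term is at most $C$. If $k>1$, then $\eta$ decreases during the stage by a factor of at least $2$. Thus the $L^2$ norm of $u$ is multiplied by at most $2^{-c_2/2}$, up to an additive constant.

\emph{Bond stage.} For an active $l$ let $l'$ be the other active index, and put $\phi_{jl}=\langle\cG_{jl}\cG_{lj}\rangle$. By (\ref{Ito})--(\ref{bond}),
\[
du_j=W\Lambda_j\sum_l\phi_{jl}\delta_{l'}\,dt+O(\beta^{-1})\,dt+d\cM_j,\qquad d[\cM_j]\le C\beta^{-1}dt .
\]
Since $|\phi_{jl}|\le C/(\Lambda_j\Lambda_l)$, this is a linear system for $u$ with coefficients $O(\beta^{-1})$, on an interval of length $\beta$. Let $\delta^0$ solve $\dot\delta^0_j=\sum_l\phi_{jl}\delta^0_{l'}$ with the same initial value as $\delta$, and let $u^0_j=W\Lambda_j\delta_j^0$. Gronwall's inequality gives, pathwise up to $\tau$,
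\begin{equation}\label{gron}
|u^0|\le C|u_{t_*}|,\qquad |u-u^0|\le C(1+\sup|\cM|),
\end{equation}
and $\E\sup|\cM|^2\le C$. By (\ref{Ward}),
\[
\sum_j\eta_j|\phi_{jl}|\le\frac1{2W}\sum_j\eta_j\big(\|\cG_{jl}\|_2^2+\|\cG_{lj}\|_2^2\big)\le\Im m+\delta_* .
\]
As $\dot\eta_j=-\Im m$, the quantity $\mathcal E=W\sum_j\eta_j|\delta_j^0|$ therefore satisfies
\[
\dot{\mathcal E}\le\delta_*W\sum_j|\delta_j^0|\le C\delta_*\beta^{-1}\mathcal E(t_*).
\]
So $\mathcal E$ grows by a factor of at most $1+C\delta_*$ during the stage.

Initially $\mathcal E$ equals the final value of $|u|$ in the preceding site stage, plus $O(K)$ if $k=2$. At the end $\eta_k=0$, so by (\ref{gron}) $\mathcal E$ equals the initial value of $|u|$ in the next site stage, up to an error bounded in $L^2$. Choose $\delta_*$ so that $(1+C\delta_*)2^{-c_2/2}<1$. Induction over the stages then gives (\ref{ubound}).

\emph{Exit probabilities.} By (\ref{gron}), the bound $|\delta_j|\le|u|/(\beta W)$ and Lemma \ref{l:bond}, $\tau$ falls in a given bond stage with probability at most $CK^2(\beta W)^{-2}+Ce^{-cW}$.

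In a site stage the drift of $\delta$ is $O(\theta)$, and its bracket grows at the rate $O(W^{-2}\eta^{-3})$. By (\ref{ubound}) and the Minkowski and Doob inequalities, the supremum of $|\delta|$ up to $\tau$ has $L^2$ norm at most $C/(\beta W)$ if $k>1$, and at most $C/K+o(1)$ if $k=1$. Chebyshev's inequality and summation over the stages finish the proof.
\end{proof}

Applying the proposition at $t=t_1$ and at $t=T$, we obtain
\begin{equation}\label{law}
\begin{gathered}
\langle(D_1-S_{11}m)^{-1}\rangle\to m\quad\text{in probability},\\
\PP\big(|\langle R(iK)\rangle-m|>K^{-1/2}\big)\le C/K+o(1).
\end{gathered}
\end{equation}

\subsection{The resolvent of the whole matrix}

\begin{proposition}\label{p:delay}
If $\beta W/n\to\infty$, then with probability at least $1-CK^{-1/2}-o(1)$
\begin{equation}\label{good}
\begin{gathered}
\Tr(Q+W^{-1})\Im R(iK)\le4,\qquad\|\cG_T\|\le K^{-1/4}N,\\
\|R(iK)VR(iK)\|_2\le K^{-9/4}W .
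\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
Put $\varepsilon_t=(W\eta_1(t))^{-1}$, so that $\varepsilon_{t_1}=o(1)$ and $\varepsilon_T=1/K$. Each stage before $t_1$ contributes at most $C/(\beta W)$ to $\int\nu$. Hence (\ref{ubound}) gives
\begin{equation}\label{int}
\int_0^t\nu\,ds+\Big\|\int_0^{t\wedge\tau}\theta\,ds\Big\|_{L^2}\le C\varepsilon_t+o(1).
\end{equation}
Let $\mathsf a=N^{-1}\Tr\cG-m$ and $\mathsf b=N^{-2}\|\cG\|_2^2$. Both are $o(1)$ at $t=0$. Let $\sigma$ be the minimum of $\tau$ and the first time at which $|\mathsf a|$ or $\mathsf b$ reaches $1$.

Before $\sigma$, (\ref{basic}) shows that $\cG\Lambda^{1/2}$ and $\Lambda^{1/2}\cG$ both satisfy $\|\cdot\|_2^2\le CN$ and $\|\cdot\|_4^2\le CN\mathsf b_{t'}^{1/2}$. By H\"older's inequality and (\ref{QV}), the drift of $\mathsf a$ is $O(\theta)$, and its bracket grows at a rate at most $C\nu\mathsf b_{t'}$. The drift of $\mathsf b$, including the It\^o term, is at most
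\[
2N^{-2}\|\cG\|_2\|\cG\Theta\cG\|_2+C\nu N^{-2}\|\cG\Lambda^{1/2}\|_2^2\|\Lambda^{1/2}\cG\|_2^2\le C\theta .
\]
Using (\ref{int}) first for $\mathsf b$ and then for $\mathsf a$, we find
\begin{equation}\label{ab}
\E\,\mathsf b_{t\wedge\sigma}\le C\varepsilon_t+o(1),\qquad
\E|\mathsf a_{t\wedge\sigma}|^2\le C\varepsilon_t^2+o(1).
\end{equation}
In particular $\PP(\sigma\le T)\le C/K+o(1)$.

In the last site stage, with $R=\cG_{11}$ and $\eta=\eta_1$, the matrix $\cG-\Phi R\Phi^*$ is Hermitian. So $\Im\cG=\Phi(\Im R)\Phi^*$ and $\Tr Q\Im R=\Im(m+\mathsf a)$. Together with (\ref{ab}), this gives the first two bounds in (\ref{good}).

For the third bound we consider, in the same stage,
\[
L=\Tr(V\Im R)^2=\eta^2\|RVR\|_2^2,\quad \ell=\Tr V\Im R=\Im(\mathsf a-\delta_1),\quad p=\eta\,\Tr VR^2 .
\]
Treating $Q$ and $W^{-1}$ separately, we see that before $\sigma$
\begin{equation}\label{crude}
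L\le2\mathsf b+C\varepsilon_t,\qquad |\Tr VR^j|\le C\eta^{1-j}\quad(j\ge2).
\end{equation}
Differentiation of (\ref{dR}) in the spectral parameter shows that the drift of $R^2$ is $\langle R^2\rangle R^2+2\delta_1R^3+3\varkappa W^{-1}R^4$. Thus $p$ satisfies (\ref{lin}), with $|p|\le C$, $|f|\le C\theta$ and $d[\cM]\le C\nu L\,dt$. We insert (\ref{ubound}), (\ref{ab}) and (\ref{crude}) into (\ref{damp}), and estimate $\ell$ directly by (\ref{ubound}) and (\ref{ab}). Since $K\varepsilon_t\le1$, this yields
\begin{equation}\label{lp}
\E\,(\ell^2+|p|^2)\one_{t<\sigma}\le C(\varepsilon_t^2+\eta^{c_2})+o(1).
\end{equation}

The drift of $\Im R$ lies between $\pm\theta\,\Im R$, so it contributes at most $2\theta L$ to the drift of $L$. The It\^o term for $L$ is a sum of four terms with $R_1,R_2\in\{R,R^*\}$:
\[
\pm\frac1{4W}\Big(\Tr(R_1VR_2)\,\Tr(R_2VR_1)+\varkappa\,\Tr\big[(R_1VR_2)^TR_2VR_1\big]\Big).
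\]
Their sum is at most $\nu(\ell^2+|p|^2+L)$. Hence the drift of $L$ is at most $3\theta L+\nu(\ell^2+|p|^2)$. By (\ref{ab}) and (\ref{crude}), $\E L_{t_1}\one_{t_1<\sigma}=o(1)$. Therefore (\ref{lp}) gives
\[
\E\,e^{-3\int_{t_1}^T\theta}L_T\one_{T<\sigma}\le o(1)+C\int_{t_1}^T\frac{\varepsilon_t^2+\eta^{c_2}}{W\eta^2}\,dt\le CK^{-3}+o(1).
\]
By (\ref{int}) and Markov's inequality, $\PP(L_T>K^{-5/2})\le CK^{-1/2}+o(1)$. As $\eta=K/W$ at the time $T$, this is the third bound.
\end{proof}

\section{Proof of Theorem \ref{t:1}}\label{s:4}

We first justify the definition (\ref{F}). The number variance of the sine process on an interval of length $r$ is $O(\log(2+r))$ \cite{Me}. Integration by parts and the independence of the $\xi_k$ show that the limit exists in $L^2$ for non-real $\zeta$, and that $F(iK)\to m$ in $L^2$ as $K\to\infty$. The series for $F(\zeta)-F(i)$ converges absolutely, so $F$ is meromorphic.

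For $\Im\zeta\le0$ the real part of $\Gamma^{-1}+iF(\zeta)$ is positive, so $\Pi_\Gamma\subset\C_+$. The same positivity for the regular part of $F$ shows that $\det(I+i\Gamma F)$ has a simple pole at each $y_k$.

\begin{lemma}\label{l:X}
Let $F^X(\zeta)$ be the upper left $M\times M$ corner of $R(\zeta)$. Under the assumptions of Proposition \ref{p:law}, the spectrum of $WX_1$ and the values of $F^X$ at finitely many fixed points of $\C$ converge jointly in law to $\{y_k\}$ and the values of $F$. This remains true if $X_1$ is formed at energies $E_N\to E$.
\end{lemma}

\begin{proof}
Condition on $D=D_1$, and put $a=S_{11}$ and $h(\omega)=\langle(D-\omega)^{-1}\rangle$. By (\ref{law}) and Proposition \ref{p:Min} we may assume that $h(am)=m+o(1)$ and $\|D\|\le W^3$. Write $X_1=Y+\sqrt t\,A'$, where $t=W^{-1/20}$, $A'$ is a GUE (GOE) matrix, and $Y-D$ is an independent one multiplied by $\sqrt{a'}$, with $a'=a-t$.

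Let $m_Y(z)=\langle(Y-z)^{-1}\rangle$. For $W^{-1/10}\le\Im z\le1$, the Gaussian Poincar\'e inequality and integration by parts give
\[
\mathrm{Var}\,m_Y\le CW^{-2}(\Im z)^{-4},\qquad
|\E m_Y-h(z+a'\E m_Y)|\le CW^{-1}(\Im z)^{-4}.
\]
So $\omega=z+a'\E m_Y$ solves $\omega-a'h(\omega)=z'$ with $z'=z+O(W^{-3/5})\in\C_+$. This equation has a unique solution in $\C_+$ \cite{Bi}. Its left side is $o(1)$ at $\omega=am$ and has bounded second derivative near this point. Moreover,
\[
\Re\big(1-a'h'(am)\big)=2a'\big\langle(\Im(D-am)^{-1})^2\big\rangle+o(1)\ge c .
\]
Hence $\omega=am+O(|z|)+o(1)$ for $|z|\le c$. By Chebyshev's inequality on a grid, with probability $1-o(1)$,
\[
m_Y(z)=m+O(|z|)+o(1)\qquad\text{for all }|z|\le c,\ \Im z\ge W^{-1/10}.
\]
Together with Harnack's inequality, this verifies the hypothesis of Proposition \ref{p:LSY}. By Rouch\'e's theorem, $\omega=t\,m_Y(\omega)$ has a simple root $t(m+o(1))$. So the density of the free convolution at $0$ is $\rho(E)+o(1)$, and the eigenvalues $y_k^X$ of $WX_1$ converge to the sine process.

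By invariance, the eigenvectors of $X_1$ are Haar distributed and independent of the eigenvalues. Let $\xi_k^X$ be $\sqrt W$ times the first $M$ coordinates of the $k$th eigenvector. Any finitely many of these vectors are asymptotically independent standard Gaussians, and
\[
F^X(\zeta)-F^X(iK)=\sum_k\xi_k^X(\xi_k^X)^*\Big(\frac1{y_k^X-\zeta}-\frac1{y_k^X-iK}\Big).
\]
By Proposition \ref{p:Min}, the terms with $|y_k^X|>r$ contribute $O(K/r)$ in mean for large $r$. So the left side converges in law to $F(\zeta)-F(iK)$, jointly with the spectrum.

By invariance again, $F^X(iK)-\langle R(iK)\rangle$ has conditional second moment at most $CW^{-2}\|R(iK)\|_2^2=C\,\Im\langle R(iK)\rangle/K$. We use (\ref{law}) and let $K\to\infty$. All the estimates are locally uniform in $E$.
\end{proof}

\begin{lemma}\label{l:comp}
If $\beta W/n\to\infty$, then for all $\zeta\in\C_+$ and $r>0$, in probability,
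\[
W^{-1}\|G_{11}(\zeta)-R(\zeta)\|_1\to0,\qquad \max_{|x_k|\le r}|w_k-1|\to0 .
\]
\end{lemma}

\begin{proof}
Here the constants may depend on $\zeta$ and $r$. We regard $P_1$ as a map onto $\C^W$, and write $G=G(\zeta)$, $R=R(\zeta)$, $R_K=R(iK)$ and
\[
d=W^{-1}\|G_{11}-R\|_1,\qquad q=\Tr(Q+W^{-1})\Im R .
\]
The variable $q$ is tight, because $\Im R\le C(K_0)\Im R(iK_0)$ and (\ref{good}) applies for any fixed $K_0$. We work on the event (\ref{good}). There (\ref{Ward}) gives $\|P_1\cG_T\|^2=\|\cG_TP_1^*\|^2\le WN/K$.

Let $\mathcal V=N^{-1}-W^{-1}P_1^*P_1$, so that $\Phi^*\mathcal V\Phi=V$. The resolvent identity gives
\[
G_{11}-R=\zeta P_1G\mathcal V\Phi R,\qquad
P_1G=\Big(1-\frac{iK}WG_{11}\Big)R_K\Phi^*+\frac\zeta NP_1G\cG_T .
\]
Therefore
\begin{equation}\label{diff}
G_{11}-R=\zeta\Big(1-\frac{iK}WG_{11}\Big)R_KVR+\frac{\zeta^2}NP_1G\,\cG_T\mathcal V\Phi R .
\end{equation}
The Ward identities imply
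\[
\|R\|_2^2\le CW^2q,\quad\|\Phi R\|_2^2\le CNWq,\quad\|P_1G\|_2^2\le CNW(q+d),
\]
and hence $\|G_{11}\|_2\le CW(\sqrt q+d)$. From (\ref{good}) we get
\[
\|R_KVR\|_1\le\|R_KQ^{1/2}\|_2\|Q^{1/2}R\|_2+W^{-1}\|R_K\|_2\|R\|_2\le CW\sqrt{q/K},
\]
\[
\|R_KVR\|_2\le CK\|R_KVR_K\|_2\le CK^{-5/4}W,\qquad
\|\cG_T\mathcal V\Phi R\|_2\le CK^{-1/4}\sqrt{NWq}.
\]
Thus (\ref{diff}) yields $d\le CK^{-1/4}(1+q)(1+d)$. Letting $N\to\infty$ and then $K\to\infty$ proves the first claim.

Now let $|x_k|\le r$, $v=\sqrt n\,P_1\psi_k$ and $v'=-iKW^{-1}R_Kv$. The eigenvalue equation can be written as
\[
\psi_k=n^{-1/2}\Phi v'+N^{-1}x_k\cG_T\psi_k .
\]
Taking norms gives $n^{-1/2}|\Phi v'|=1+O(K^{-1/4})$. Applying $P_1$ gives $|v-v'|\le CK^{-1/2}$. Finally,
\[
\big|n^{-1}|\Phi v'|^2-|v'|^2\big|=W|(v',Vv')|\le\frac{K^2}W\|R_KVR_K\|_2|v|^2\le K^{-1/4}|v|^2 .
\]
Hence $w_k=|v|^2=1+O(K^{-1/4})$.
\end{proof}

We can now prove Theorem \ref{t:1}. The Stieltjes transforms of the measure with masses $w_k$ at the points $x_k$ and of the counting measure of $\{y_k^X\}$ are $\langle G_{11}(\zeta)\rangle$ and $\langle R(\zeta)\rangle$. By Lemma \ref{l:comp}, the counting measures of $\{x_k\}$ and $\{y_k^X\}$ therefore differ by $o(1)$ vaguely, in probability. By invariance, the entries of $F_N(\zeta)-F^X(\zeta)$ have conditional absolute mean at most $W^{-1}\|G_{11}-R\|_1$. So Lemma \ref{l:X} shows that $(\{x_k\},F_N)$ converges in law to $(\{y_k\},F)$.

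By Skorokhod's theorem we may assume that this convergence is almost sure. For Herglotz functions it is then locally uniform away from the points $y_k$. Since $\det(\mathcal H-z)=\det(H-z)\det(I+i\Gamma F_N(\zeta))$ for $z=E+\zeta/N$, the points of $\Pi_N$ in the disc $|\zeta|<r$ are the zeros of the holomorphic function
\begin{equation}\label{loc}
\prod_{|x_k|<r}(\zeta-x_k)\cdot\det(I+i\Gamma F_N(\zeta)).
\end{equation}
If $\pm r\notin\{y_k\}$, these functions converge uniformly on the circle $|\zeta|=r$, and hence in the disc. Hurwitz's theorem gives $\Pi_N\to\Pi_\Gamma$.

The resolvents of $\mathcal H^*$ and $H$ at $E+i/N$ have norm at most $N$, and their difference has rank at most $M$. Comparing the imaginary parts of their traces, we get
\begin{equation}\label{UI}
\sum_{\zeta\in\Pi_N}|\zeta+i|^{-2}\le2M+\sum_k(1+x_k^2)^{-1}.
\end{equation}
By Proposition \ref{p:Min}, all moments of the right side are bounded uniformly in $N$. Hence all correlation measures converge. \hfill$\square$

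\section{Proof of Theorem \ref{t:2}}\label{s:5}

\begin{lemma}\label{l:MW}
Let $I$ be a fixed bounded interval and let $N$ be large. For every $j$,
\begin{equation}\label{Weg}
\E\sum_{x_k\in I}n|P_j\psi_k|^2\le C|I| .
\end{equation}
Let $4\le n_0<n$ and $\pi_k=\sum_{j\le n_0}|P_j\psi_k|^2$. For every interval $J$ with $|J|\ge W^{-1/2}$,
\begin{equation}\label{anti}
\E\sum_{x_k\in I}w_k\,\one\Big\{\log\frac{w_k}{1-\pi_k}\in J\Big\}\le C|I|\Big(|J|\sqrt{W/n_0}+e^{-cW}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu_l$ be the eigenvalues of the Schur complement of $H-\lambda$ onto the $j$th block. Let $\Psi_l\in\C^N$ be its unit eigenvectors, extended so that $(H-\lambda)\Psi_l$ vanishes on the other blocks. Write $A_j=A^\circ+tI$ with $\Tr A^\circ=0$, so that $t$ is an independent Gaussian variable. As $t$ varies, the eigenvalues of $H$ move with velocities $|P_j\psi_k|^2$, the $\mu_l$ move with velocity $1$, and the $\Psi_l$ do not change. Changing the variable from $t$ to the eigenvalue, we get for any bounded scale-invariant function $f$
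\begin{equation}\label{coarea}
\E\sum_{x_k\in I}|P_j\psi_k|^2f(\psi_k)=\int_{E+I/N}d\lambda\,\lim_{s\to0}\frac1{2s}\,\E\sum_{|\mu_l|\le s}f(\Psi_l).
\end{equation}
With $f=1$, Proposition \ref{p:Min} gives (\ref{Weg}).

To prove (\ref{anti}), apply (\ref{coarea}) to the first block. Fix $\lambda$ and $l$, and form the $X_j$ at the energy $\lambda$. The change of variables from $(A_j,B_j)$ to $(X_j,B_j)$ has unit Jacobian, and
\[
A_j=X_j+\lambda+\Sigma_j,\qquad \Sigma_j=B_jX_{j+1}^{-1}B_j^* .
\]
Let $\phi_j$ be the blocks of $\Psi_l$ and put $v_j=\phi_j/|\phi_j|$. Write $B_j=e^{t_j}v_jb_j^*+B_j^\perp$, where $|b_j|=1$ and $v_j^*B_j^\perp=0$. Since $\phi_{j+1}=-X_{j+1}^{-1}B_j^*\phi_j$, the directions $v_j$ do not depend on the variables $t_i$.

Let $\mathcal F$ be generated by all $X_j$, $b_j$ and $B_j^\perp$. The matrix $A_j$ involves only $t_j$. So given $\mathcal F$ the $t_j$ are independent, with densities $p_j\propto e^{-\varphi_j}$, where
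\[
\varphi_j(t)=(2-\varkappa)W\Big(-t+\frac{e^{2t}}{2\beta}+\frac{\Tr A_j(t)^2}{4S_{jj}}\Big).
\]
For the normalized vector $\Psi_l$, the logarithm in (\ref{anti}) equals
\[
Y=\log n-\log\sum_{j>n_0}|\phi_j|^2 .
\]
This is $-2\sum_{j\le n_0}t_j$ plus a function of $\mathcal F$ and $(t_j)_{j>n_0}$.

Call $j$ \emph{regular} if $\|A_j\|\le3$ and $\|B_j\|\le3\sqrt\beta$. Call it \emph{good} if in addition $|\Sigma_jv_j|\le10$. Given $\mathcal F$, these are conditions on $t_j$ alone. Replacing $t_j$ by $t_j+s$ adds to $A_j$ the matrix
\[
(e^s-1)(v_jv_j^*\Sigma_j+\Sigma_jv_jv_j^*)+(e^s-1)^2(v_j,\Sigma_jv_j)\,v_jv_j^*,
\]
which has rank at most two. Hence $|\varphi_j''|\le CW$ within distance $1$ of any good value $t$. With $h=W^{-1/2}$, such a value satisfies
\[
p_j(t)\le C\big(p_j(t-2h)+p_j(t+2h)\big).
\]
Let $q_j$ be the largest $p_j$-mass of an interval of length $h$. Integrating over the good part of such an interval, we find $\PP(j\text{ good}\mid\mathcal F)\le C(1-q_j)$.

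For $j\ge2$ we have
\[
\Sigma_j\phi_j=-B_j\phi_{j+1}=(A_j-\lambda)\phi_j+B_{j-1}^*\phi_{j-1}.
\]
So if $j$ and $j+1$ are both regular, one of them is good: $j$ if $|\phi_{j+1}|\le|\phi_j|$, and $j+1$ otherwise. Let $\Omega$ be the event that at least half of the pairs $(2,3),(4,5),\dots$ in $[2,n_0]$ consist of regular indices. It does not depend on $A_1$, and $\PP(\Omega^c)\le Ce^{-cW}$.

If $\PP(\Omega\mid\mathcal F)\ge1/2$, then $\sum_{j\le n_0}(1-q_j)\ge cn_0$. Thus Proposition \ref{p:KR} gives, in all cases,
\[
\PP(Y\in J\mid\mathcal F)\le C|J|\sqrt{W/n_0}+2\,\PP(\Omega^c\mid\mathcal F).
\]
Multiply this by $\one_{|\mu_l|\le s}$, which is $\mathcal F$-measurable, sum over $l$, and take the expectation. Proposition \ref{p:Min}, applied to $A_1$ with all other blocks fixed, and (\ref{coarea}) give (\ref{anti}).
\end{proof}

\noindent\emph{Proof of (i).} Fix a small $s>0$ and take $n_0=\lceil sn\rceil$. By (\ref{Weg}), the mean number of $x_k\in I$ with $\pi_k>1/2$ or $w_k>1/s$ is at most $C|I|s+o(1)$. By (\ref{anti}) and $W/n\to0$, the mean number of the remaining ones with $w_k\ge s$ tends to $0$. Hence $\max_{x_k\in I}w_k\to0$ in probability.

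With (\ref{Weg}) this gives $\sum_kw_k/(1+x_k^2)\to0$, and by invariance $\Im F_N(i)\to0$, in probability. On $\mathcal K$ we have $\Im F_N(\zeta)\le C(\mathcal K)\Im F_N(i)$. So with probability $1-o(1)$ the real part of $\Gamma^{-1}+iF_N$ is positive on $\mathcal K$, and then $\Pi_N(\mathcal K)=0$. Convergence of the mean follows from (\ref{UI}).

\medskip
\noindent\emph{Proof of (ii).} The process $\Pi_\Gamma$ is non-empty with positive probability, since a small $\xi_k$ produces a zero near $y_k$. In view of (i), we may therefore pass to a subsequence on which $n/W\to c_0\in(0,\infty)$. For small $h$, take $n_0=\lceil h^{3/2}n\rceil$. We use (\ref{Weg}) when $\pi_k>h$, and (\ref{anti}) with $J=[-h,3h]$ otherwise. This gives
\begin{equation}\label{noatom}
\limsup\E\,\#\{k:\ x_k\in I,\ |\log w_k|<h\}\le C(c_0)|I|\,h^{1/4}.
\end{equation}

Write $F_N(\zeta)=\sum_kw_k\tilde\xi_k\tilde\xi_k^*/(x_k-\zeta)$, where $\tilde\xi_k$ consists of the first $M$ coordinates of $\sqrt WP_1\psi_k/|P_1\psi_k|$. By invariance, each $\tilde\xi_k$ is asymptotically a standard Gaussian vector, conditionally on all $(x_l,w_l)$. The matrix $F_N(0)=F^X(0)$ is tight by Lemma \ref{l:X}, and (\ref{Weg}) controls the series for $F_N(\zeta)-F_N(0)$.

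So along a further subsequence $\{(x_k,w_k,\tilde\xi_k)\}$ and $F_N$ converge jointly in law. We keep the same notation for the limit points and call the limit function $\tilde F$. The limit points $x_k$ are distinct by Proposition \ref{p:Min}. As in Section \ref{s:4}, for every deformation $\Pi_N$ converges, together with its density, to the zeros of (\ref{loc}) with $\tilde F$ in place of $F_N$.

We show that each of the two convergences in (ii) would imply
\begin{equation}\label{same}
\{(x_k,w_k\,\tilde\xi_k^*\Gamma\tilde\xi_k)\}\ \text{ and }\ \{(y_k,\xi_k^*\Gamma\xi_k)\}\ \text{ have the same intensity.}
\end{equation}
This suffices. Indeed, comparing the moments of order $0$, $1$ and $2$ of the second coordinates shows that the $x_k$ have intensity $\rho(E)$ and that all $w_k=1$. For small $h$ this contradicts (\ref{noatom}).

Suppose first that the densities converge for the deformations $t\Gamma$ along a sequence $t\to0$. In a fixed disc, the zeros of the limit of (\ref{loc}) are $x_k+itw_k\tilde\xi_k^*\Gamma\tilde\xi_k+O(t^2)$, one for each $x_k$. The same expansion holds for $\Pi_{t\Gamma}$. Divide the imaginary parts by $t$ and let $t\to0$. The bound (\ref{UI}) is uniform in $t$, so we obtain (\ref{same}).

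Now let $M=1$, and suppose that $\Pi_N\to\Pi_\Gamma$ in law. Let $s_N$, $\tilde s$, $s$ and $s_*$ be the images of $F_N$, $\tilde F$, $F$ and $m$ under the map $f\mapsto(1+i\gamma_1f)/(1-i\gamma_1f)$. The assumption $(E,\gamma_1)\ne(0,1)$ means that $s_*\ne0$.

For real $x$, Lemma \ref{l:X} at the energy $E+x/N$ gives $\E s_N(x)\to\E s(0)$. Since $s_N$ is holomorphic and bounded by $1$ in $\C_+$, the Poisson formula yields $\E\tilde s(\zeta)=\E s(0)$ for all $\zeta\in\C_+$. The same argument for $n=1$ gives $\E s(\zeta)=\E s(0)$. As $s(iK)\to s_*$ in probability, this constant is $s_*$.

The functions $\tilde s$ and $s$ are inner in $\C_+$ and meromorphic in $\C$, and we can couple them so that they have the same zeros. By the canonical factorization, $\tilde s=e^{i\vartheta+i\kappa\zeta}s$ with real random $\vartheta$ and $\kappa$. Here $\kappa\ge0$, because $|\tilde s|\le1$ and $s_*\ne0$. Letting $K\to\infty$ in $\E\tilde s(iK)=s_*$, we get $\E\,e^{i\vartheta}\one_{\kappa=0}=1$. So $\tilde F=F$ almost surely. Every $x_k$ is a pole of $\tilde F$, since otherwise the limit of $\Pi_N$ would have a real point. Comparing poles and residues gives (\ref{same}). \hfill$\square$

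\section{Appendix}

\begin{proposition}[{\cite[Theorem 3]{PSSS}}]\label{p:Min}
Let $Y$ be a $d\times d$ matrix which is the sum of a deterministic Hermitian (real symmetric) matrix and a direct sum of independent GUE (GOE) blocks. Let $\mathcal N$ be the number of its eigenvalues in an interval $I$. Then, with an absolute constant $C$,
\[
\E\,\mathcal N(\mathcal N-1)\cdots(\mathcal N-k+1)\le(Cd|I|)^k,\qquad k\ge1 .
\]
\end{proposition}

By conditioning and rescaling, the same holds when the blocks are multiplied by factors not smaller than $6^{-1/2}$. In particular, for a suitable absolute constant $C'$,
\begin{equation}\label{tail}
\PP(\mathcal N\ge C'd|I|)\le e^{-d|I|}.
\end{equation}

The next statement is a special case of \cite[Theorem 2.2]{LSY}. That paper gives the proof in the real case and states that it holds in the complex case as well.

\begin{proposition}\label{p:LSY}
Let $Y$ be a deterministic real symmetric (Hermitian) $W\times W$ matrix with $\|Y\|\le W^C$. Assume that
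\[
c\le\Im\langle(Y-z)^{-1}\rangle\le C\qquad\text{for }|\Re z|\le W^{-1/50},\quad W^{-1/10}\le\Im z\le10 .
\]
Let $t=W^{-1/20}$ and let $A'$ be a GOE (GUE) matrix. Let $\rho_t$ be the density at $0$ of the free convolution of the spectral measure of $Y$ with the semicircle law of variance $t$. Then the correlation functions of the eigenvalues of $W\rho_t(Y+\sqrt tA')$ converge vaguely to those of the sine process of intensity one.
\end{proposition}

By Proposition \ref{p:Min}, the limiting correlation functions determine the process, so this also gives convergence in law.

\begin{proposition}[Kolmogorov--Rogozin inequality, \cite{Ro}]\label{p:KR}
Let $t_j$ be finitely many independent real random variables, and let $q_j=\sup_x\PP(t_j\in[x,x+h])$. Then for every interval $J$ with $|J|\ge h$,
\[
\PP\Big(\sum_jt_j\in J\Big)\le C\,\frac{|J|}h\Big(\sum_j(1-q_j)\Big)^{-1/2}.
\]
\end{proposition}

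\end{document}
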